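\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\pa}{\partial}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\begin{frontmatter}
\title{Weak and strong extensions of first order systems with Osgood coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the moduli of continuity for which Friedrichs' identity of weak and strong extensions is true. If the coefficients of a first order system have an Osgood modulus of continuity and locally bounded divergence, then smooth functions are dense in its graph space in $L^p$, $1<p<\infty$. For every other modulus this fails already in the plane. The same condition is optimal for the Meyers--Serrin theorem for families of vector fields in three or more dimensions, and for the well-posedness of symmetric hyperbolic systems in $L^2$. The main step is a uniform estimate of commutators with convolution operators whose kernels are spread over many scales.
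\end{abstract}
\end{frontmatter}

\section{Introduction}
Let $\Omega\subset\R^d$ be an open set and consider the first order system
\begin{equation}\label{L}
Lu=\sum_{j=1}^dA_j(x)\pa_ju+B(x)u,\qquad u:\Omega\to\C^N,
\end{equation}
where $A_j$ and $B$ are complex $N'\times N$ matrices. We ask how regular the $A_j$ have to be in order that every $u\in L^p$ with $Lu\in L^p$ be a limit of smooth functions in the graph norm. No ellipticity, symmetry or rank condition is imposed. By a \emph{modulus} we mean a continuous, strictly increasing, concave function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$, normalized by $\omega(1)=1$. The coefficients are subject to the following assumptions.
\begin{enumerate}
\item[(A1)] For every compact set $K\subset\Omega$ there is a constant $C_K$ such that
$$|A_j(x)-A_j(y)|\le C_K\,\omega(|x-y|)\quad\text{for }x,y\in K,\ j=1,\dots,d.$$
\item[(A2)] The matrix $B$ and the distributional divergence $a:=\sum_j\pa_jA_j$ belong to $L^\infty_{\rm loc}(\Omega)$.
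\end{enumerate}
Assumption (A2) says that both $L$ and its formal adjoint have locally bounded coefficients. The condition on $a$ is automatic when $\omega(s)=s$. Our answer is that the approximation is possible for all such systems precisely when $\omega$ satisfies the Osgood condition
\begin{enumerate}
\item[(O)] $\displaystyle\int_0^1\frac{ds}{\omega(s)}=\infty$.
\end{enumerate}

The approximation property is Friedrichs' identity of weak and strong extensions \cite{Fr44}, see also H\"ormander \cite{Ho}. It justifies the energy identities on which the theory of symmetric hyperbolic systems rests \cite{Fr54}. For the gradient it is the theorem of Meyers and Serrin \cite{MS}. For families of vector fields it is a basic fact of analysis in Carnot--Carath\'eodory spaces, cf.~Franchi, Serapioni and Serra Cassano \cite{FSS} and Garofalo and Nhieu \cite{GN}. These results need locally Lipschitz coefficients, because the natural bound for the commutator of $L$ with a mollifier of width $r$ is $\omega(r)/r$. The commutator lemma of DiPerna and Lions \cite{DL} allows for coefficients in $W^{1,q}$. It loses integrability when $q<\infty$, and it still uses one full derivative.

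Below one derivative, most of what is known concerns a single real vector field. Uniqueness for the transport or continuity equation was proved by Bahouri and Chemin \cite{BaCh} for log-Lipschitz fields and by Ambrosio and Bernard \cite{AB} for Osgood fields, see also \cite{FM}. For one field, uniqueness and smooth approximation are related by duality, cf.~Bouchut and Crippa \cite{BoCr}. This does not provide a common approximating sequence for several fields, and a general system has no flow. For microlocally symmetrizable systems with log-Lipschitz coefficients, and without any condition on the divergence, Colombini, Del Santo, Fanelli and M\'etivier \cite{CDFM} obtained well-posedness with a loss of derivatives.

The closest work is that of De Philippis and Franchi \cite{DF}. They prove uniqueness and renormalization of bounded solutions of the transport equation for a divergence free field of Osgood--Sobolev class, assuming in addition that $\omega(\lambda s)\le C\lambda^\beta\omega(s)$ for some $\beta>0$ and all $s,\lambda\in(0,1]$. They work with a weighted Littlewood--Paley energy instead of the usual commutator, which by Franchi and Johansson \cite{FJ} can be unbounded in that class. Two ingredients of our proof are present in \cite{DF}: the scales are weighted by the increments of the Osgood integral, and the resulting sum is estimated by maximal and square functions. Kernels averaged over many scales were used earlier, in compactness arguments, by Bresch and Jabin \cite{BJ}. We show that there is one sequence of mollifiers, depending only on $\omega$, whose commutators with all admissible systems tend to zero. We choose the scales so that $\omega(r)$, rather than $r$, is halved at each step. This removes every restriction on $\omega$ other than (O), so the coefficients need not even be H\"older continuous.

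We now fix the notation. We write $u\cdot v=\sum_\mu u_\mu v_\mu$ for the bilinear product, $\|\cdot\|_p$ for the norm in $L^p$, $(\cdot,\cdot)$ for the scalar product in $L^2$ and $p'$ for the conjugate exponent. The ball of radius $r$ centred at the origin is $B_r$. For $u\in L^1_{\rm loc}(\Omega)$ we define the distributions
$$\D u=\sum_j\pa_j(A_ju),\qquad Lu=\D u+(B-a)u.$$
For smooth $u$ this agrees with \eqref{L}. For smooth scalar $\psi$ we have
\begin{equation}\label{leibniz}
L(\psi u)=\psi Lu+\sum_j(\pa_j\psi)A_ju.
\end{equation}
The transposed operator is $L^t\varphi=-\sum_jA_j^T\pa_j\varphi+(B-a)^T\varphi$.

\begin{definition}
Let $1\le p<\infty$. The domain of the weak extension of $L$ is the Banach space
$$W^p_L(\Omega)=\{u\in L^p(\Omega):Lu\in L^p(\Omega)\}$$
with the norm $\|u\|_p+\|Lu\|_p$. The domain of the strong extension, $H^p_L(\Omega)$, is the closure of $C^\infty(\Omega)\cap W^p_L(\Omega)$ in this space.
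\end{definition}

Our main result reads as follows.

\begin{theorem}\label{main}
Let $\omega$ be a modulus and $1<p<\infty$.
\begin{enumerate}
\item[(i)] If (O) holds, then $H^p_L(\Omega)=W^p_L(\Omega)$ for every open set $\Omega$ and every system satisfying (A1)--(A2).
\item[(ii)] If (O) fails and $d\ge2$, then there is a $2\times2$ system on $\R^d$ with bounded coefficients, $|A_j(x)-A_j(y)|\le C\omega(|x-y|)$ and $a=B=0$, such that $H^p_L(\Omega)\ne W^p_L(\Omega)$ for every open set $\Omega$ containing the origin.
\end{enumerate}
\end{theorem}

A family of real vector fields $X_i=b_i\cdot\nabla$, $i=1,\dots,N'$, defines a system $Xu=(X_1u,\dots,X_{N'}u)$ with $N=1$ and $B=0$. For such systems we also reach the exponent $p=1$.

\begin{theorem}\label{fields}
Let $\omega$ be a modulus and $1\le p<\infty$.
\begin{enumerate}
\item[(i)] If (O) holds, then $H^p_X(\Omega)=W^p_X(\Omega)$ for every open set $\Omega$ and every finite family of real vector fields satisfying (A1)--(A2).
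\item[(ii)] If (O) fails and $d\ge3$, then $H^p_X(\R^d)\ne W^p_X(\R^d)$ for some bounded, real, divergence free field with $|b(x)-b(y)|\le C\omega(|x-y|)$.
\end{enumerate}
\end{theorem}

The third result concerns the Cauchy problem
\begin{equation}\label{cauchy}
\pa_tu+\sum_jA_j(t,x)\pa_ju+B(t,x)u=f\ \text{ in }(0,T)\times\R^d,\qquad u(0)=u_0,
\end{equation}
under the assumption
\begin{enumerate}
\item[(A3)] The coefficients are measurable, the matrices $A_j$ are bounded and Hermitian, and for some $\lambda\in L^1(0,T)$
$$|A_j(t,x)-A_j(t,y)|\le\lambda(t)\,\omega(|x-y|),\qquad |a(t,x)|+|B(t,x)|\le\lambda(t).$$
\end{enumerate}
A weak solution is a function $u\in L^\infty(0,T;L^2)$ such that
$$\int_0^T\!\!\int u\cdot(-\pa_t\varphi+L^t\varphi)\,dx\,dt=\int_0^T\!\!\int f\cdot\varphi\,dx\,dt+\int u_0\cdot\varphi(0)\,dx$$
for all $\varphi\in C_c^\infty((-\infty,T)\times\R^d)$.

\begin{theorem}\label{hyp}
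Let $\omega$ be a modulus.
\begin{enumerate}
\item[(i)] Assume (O) and (A3). For $u_0\in L^2(\R^d)$ and $f\in L^1(0,T;L^2)$ problem \eqref{cauchy} has exactly one weak solution. It belongs to $C([0,T];L^2)$ and for all $t\in[0,T]$
\begin{equation}\label{energy}
\|u(t)\|_2^2=\|u_0\|_2^2+\int_0^t\big[2\Re(f-Bu,u)+(au,u)\big]\,ds.
\end{equation}
\item[(ii)] If (O) fails and $d\ge2$, then there is a time independent system satisfying (A3), with $a=B=0$, for which \eqref{cauchy} with $f=0$ and some $u_0$ has two different weak solutions. Both belong to $C([0,T];L^2)$ and conserve the $L^2$ norm.
\end{enumerate}
\end{theorem}

Two borderline questions are not decided here: Theorem~\ref{main}(i) for general systems when $p=1$, and the optimal modulus for real vector fields in the plane.

Section~\ref{prelim} contains the Littlewood--Paley tools and the uniform estimate of the commutators. In Section~\ref{approx} we construct the mollifiers and prove the approximation theorem. Theorem~\ref{main} is proved in Section~\ref{proof1}, and Theorems~\ref{fields} and~\ref{hyp} in Section~\ref{proof2}. Section~\ref{examples} gives examples. The appendix supplies a chain rule in $L^1$ and treats approximation up to a Lipschitz boundary.

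\section{Preliminaries}\label{prelim}
In this section and the next one, $C$ depends only on the dimensions, the exponents and the kernel $\rho$ fixed below. By concavity $\omega(s)/s$ is nonincreasing. Hence $\omega$ is subadditive and
\begin{equation}\label{concave}
\frac sr\le\frac{\omega(s)}{\omega(r)}\quad\text{for }0<s\le r.
\end{equation}
For $n\ge0$ we define the scales $r_n$ and the weights $\tau_n$ by
$$\omega(r_n)=2^{-n},\qquad \tau_n=\frac{r_n}{\omega(r_n)}.$$

\begin{lemma}\label{scales}
We have $r_{n+1}\le r_n/2$ and $\tau_n\le1$. If (O) holds, then $\sum_n\tau_n=\infty$.
\end{lemma}
\begin{proof}
The two inequalities follow from \eqref{concave} and $r_0=1$. Moreover,
$$\int_{r_{n+1}}^{r_n}\frac{ds}{\omega(s)}\le\frac{r_n}{\omega(r_{n+1})}=2\tau_n.\qedhere$$
\end{proof}

Fix a nonnegative $\rho\in C_c^\infty(B_1)$ with $\int\rho=1$. It need not be even. Put
$$\rho_n(x)=r_n^{-d}\rho(x/r_n),\qquad J_nu=\rho_n*u.$$
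Let $\M$ be the Hardy--Littlewood maximal operator and $\M^2=\M\circ\M$. Recall that $|u|\le\M u$ a.e.

\begin{lemma}\label{maximal}
The operator $\M$ is bounded in $L^q(\R^d)$ for $1<q\le\infty$. For $1<p<\infty$ it satisfies the Fefferman--Stein inequality
$$\Big\|\Big(\sum_m|\M f_m|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_m|f_m|^2\Big)^{1/2}\Big\|_p.$$
Furthermore, for all $r>0$,
$$\int r^{-d}(1+|x-z|/r)^{-d-1}|u(z)|\,dz\le C\M u(x).$$
\end{lemma}
These facts can be found in \cite{Gr}.

Let $\phi\in C_c^\infty(\R^d)$ be equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_m$ be the Fourier multiplier with the symbol $\phi(r_m\xi)$, and set $\Delta_0=P_0$ and $\Delta_m=P_m-P_{m-1}$ for $m\ge1$.

\begin{lemma}\label{LP}
Let $u\in L^p(\R^d)$, $1<p<\infty$. Then $u=\sum_m\Delta_mu$ in $L^p$ and
\begin{enumerate}
\item[(i)] $\big\|(\sum_m|\Delta_mu|^2)^{1/2}\big\|_p\le C\|u\|_p$,
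\item[(ii)] $|\Delta_mu(x)-\Delta_mu(y)|\le Cr_m^{-1}|x-y|\,\M\Delta_mu(x)$ whenever $|x-y|\le2r_m$,
\item[(iii)] for $m\ge1$ one can write $\Delta_mu=w_m-J_{m-1}w_m$ with $|w_m|\le C\M\Delta_mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
The series converges because $P_m$ is an approximate identity. For $m\ge1$ the symbol of $\Delta_m$ is supported in the annulus $1/r_{m-1}\le|\xi|\le1/r_{m+1}$, and every $\xi$ lies in at most three of these annuli. The derivatives of order $l$ of each symbol are bounded by $C_l|\xi|^{-l}$. By Mikhlin's multiplier theorem the finite sums $\sum\pm\Delta_m$ are bounded in $L^p$, uniformly in the signs. Khintchine's inequality then gives (i).

The function $\Delta_mu$ is unchanged by the multiplier $\phi(r_m\xi/2)$, which is the convolution with a fixed Schwartz function dilated to the scale $r_m$. The mean value theorem applied to this kernel, together with Lemma~\ref{maximal}, gives (ii).

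Since $\rho$ is a smooth probability density, $|\hat\rho(\xi)|<1$ for $\xi\ne0$. Therefore
$$\kappa(\xi)=\big(1-\phi(2\xi)\big)\frac{\hat\rho(\xi)}{1-\hat\rho(\xi)}$$
is a Schwartz function, and $(1-\hat\rho)(1+\kappa)=1$ for $|\xi|\ge1$. Define $w_m$ by applying the multiplier $1+\kappa(r_{m-1}\xi)$ to $\Delta_mu$. Then $w_m-J_{m-1}w_m=\Delta_mu$, and the bound for $w_m$ follows from Lemma~\ref{maximal}.
\end{proof}

The commutator estimate holds for a class of coefficients wider than (A1), at no additional cost. For $1<q\le\infty$ we consider the following global condition, which is the Osgood--Sobolev condition of \cite{DF} with a divergence allowed.
\begin{enumerate}
\item[(H$_q$)] $A_j\in L^\infty(\R^d)$, and there is a nonnegative $g\in L^q(\R^d)$ such that $a$ is a function with $|a|\le g$ and, for all $x,y$ outside a null set,
$$|A_j(x)-A_j(y)|\le\omega(|x-y|)\big(g(x)+g(y)\big).$$
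\end{enumerate}
Introduce the matrix kernels
\begin{align*}
\Gamma_n(x,y)&=\sum_j(\pa_j\rho_n)(x-y)\big(A_j(x)-A_j(y)\big),\\
E_n(x,y)&=\int\rho_n(x-z)\,a(z)\,\rho_n(z-y)\,dz,\\
T_n(x,y)&=\tau_n\big(\Gamma_n(x,y)+E_n(x,y)\big).
\end{align*}
We use the same letters for the corresponding integral operators. Differentiating under the integral sign gives $\D J_n-J_n\D=\Gamma_n+aJ_n$. Since $E_n=J_naJ_n$, we obtain
\begin{equation}\label{identity}
\D J_nu-J_n\D u=\tau_n^{-1}T_nu+(I-J_n)(aJ_nu).
\end{equation}
The term $E_n$ has been added in order to make the cancellation in the next lemma exact.

\begin{lemma}\label{kernels}
Assume (H$_q$) and put $G=\M g$. For $x,y,y'$ outside a null set:
\begin{enumerate}
\item[(i)] $T_n(x,y)=0$ if $|x-y|>2r_n$, and $|T_n(x,y)|\le Cr_n^{-d}(G(x)+G(y))$,
\item[(ii)] $\int T_n(x,z)\,dz=0$,
\item[(iii)] if $|y-y'|\le r_n$, then
$$|T_n(x,y)-T_n(x,y')|\le Cr_n^{-d}\,\frac{\omega(|y-y'|)}{\omega(r_n)}\big(G(x)+G(y)+G(y')\big).$$
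\end{enumerate}
The transposed kernel $T_n(y,x)^T$ has the same three properties.
\end{lemma}
\begin{proof}
The support property is clear. We have $|\nabla\rho_n|\le Cr_n^{-d-1}$ and $\tau_n\omega(r_n)=r_n$, so that $\tau_n|\Gamma_n(x,y)|\le Cr_n^{-d}(g(x)+g(y))$. Moreover,
\begin{equation}\label{En}
|E_n(x,y)|+r_n|\nabla_yE_n(x,y)|\le Cr_n^{-2d}\int_{|z-x|\le r_n}g(z)\,dz\le Cr_n^{-d}G(x).
\end{equation}
As $\tau_n\le1$, this proves (i). Property (ii) follows from
$$\int\Gamma_n(x,z)\,dz=-\sum_j(\pa_j\rho_n*A_j)(x)=-(\rho_n*a)(x)=-\int E_n(x,z)\,dz.$$
For (iii) we write
\begin{align*}
\Gamma_n(x,y)-\Gamma_n(x,y')
&=\sum_j\big(\pa_j\rho_n(x-y)-\pa_j\rho_n(x-y')\big)\big(A_j(x)-A_j(y)\big)\\
&\quad+\sum_j\pa_j\rho_n(x-y')\big(A_j(y')-A_j(y)\big).
\end{align*}
The first sum vanishes unless $|x-y|\le2r_n$. After multiplication by $\tau_n$ the two sums are bounded, respectively, by
$$Cr_n^{-d}\frac{|y-y'|}{r_n}\big(g(x)+g(y)\big)\quad\text{and}\quad Cr_n^{-d}\frac{\omega(|y-y'|)}{\omega(r_n)}\big(g(y)+g(y')\big).$$
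Together with \eqref{En} and \eqref{concave} this gives (iii). Finally, $T_n(y,x)^T$ is the kernel produced by the same formulas from $A_j^T$ and $\rho(-\,\cdot)$.
\end{proof}

Each $T_n$ is of size one. The next lemma, on which the paper depends, shows that any sum of these operators is still of size one.

\begin{lemma}\label{uniform}
Assume (H$_q$), and let $1<p<\infty$ and $\frac1s=\frac1p+\frac1q<1$. Then for every finite set $F$ of indices
$$\Big\|\sum_{n\in F}T_nu\Big\|_s\le C\|g\|_q\|u\|_p,$$
where $C$ does not depend on $F$.
\end{lemma}
\begin{proof}
Let $v\in L^{s'}$ and put $U_m=\M^2\Delta_mu$, $V_l=\M^2\Delta_lv$. We first estimate $T_n\Delta_mu$.

Let $m\le n$. By Lemma~\ref{kernels}(ii),
$$T_n\Delta_mu(x)=\int T_n(x,y)\big(\Delta_mu(y)-\Delta_mu(x)\big)\,dy.$$
In this integral $|x-y|\le2r_n\le2^{m-n+1}r_m$. Lemmas~\ref{LP}(ii) and~\ref{kernels}(i) yield
\begin{equation}\label{low}
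|T_n\Delta_mu(x)|\le C2^{m-n}\,\M G(x)\,\M\Delta_mu(x).
\end{equation}

Let $m>n$. By Lemma~\ref{LP}(iii),
$$T_n\Delta_mu(x)=\iint\big(T_n(x,y)-T_n(x,y')\big)\rho_{m-1}(y'-y)\,w_m(y)\,dy'\,dy.$$
Here $|y-y'|\le r_{m-1}\le r_n$, and the integrand vanishes for $|x-y|>3r_n$. Since $\omega(r_{m-1})/\omega(r_n)=2^{n-m+1}$, Lemma~\ref{kernels}(iii) gives
\begin{equation}\label{high}
|T_n\Delta_mu(x)|\le C2^{n-m}r_n^{-d}\int_{|x-y|\le3r_n}\big(G(x)+\M G(y)\big)\M\Delta_mu(y)\,dy.
\end{equation}

We multiply \eqref{low} and \eqref{high} by $|\Delta_lv(x)|$ and integrate. In the term of \eqref{high} containing $G(x)$ we integrate first in $y$, and in the other term first in $x$. In both cases the result is
$$\Big|\int T_n\Delta_mu\cdot\Delta_lv\,dx\Big|\le C2^{-|n-m|}\int\M G\;U_mV_l\,dx.$$
The same argument for the transposed kernel gives this bound with $2^{-|n-l|}$ in place of $2^{-|n-m|}$. We take the geometric mean of the two bounds.

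By Lemma~\ref{kernels}(i) each $T_n$ is bounded from $L^p$ to $L^s$, so we may expand $u$ and $v$ into their series. The Cauchy--Schwarz and Young inequalities for sequences give
\begin{align*}
\sum_n\Big|\int T_nu\cdot v\,dx\Big|
&\le C\int\M G\sum_n\Big(\sum_m2^{-\frac{|n-m|}2}U_m\Big)\Big(\sum_l2^{-\frac{|n-l|}2}V_l\Big)dx\\
&\le C\int\M^2g\,\Big(\sum_mU_m^2\Big)^{1/2}\Big(\sum_lV_l^2\Big)^{1/2}dx.
\end{align*}
We have $\frac1q+\frac1p+\frac1{s'}=1$ and $1<p,s'<\infty$. By H\"older's inequality, Lemma~\ref{maximal} and Lemma~\ref{LP}(i), the last integral is at most $C\|g\|_q\|u\|_p\|v\|_{s'}$. The lemma follows by duality.
\end{proof}

\section{Approximation theorem}\label{approx}
So far the Osgood condition has played no role in the estimates. We assume it throughout this section. By Lemma~\ref{scales}, for every $k\ge1$ we can choose $n_k\ge k$ such that $\Theta_k:=\sum_{n=k}^{n_k}\tau_n\ge k$. Define
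\begin{equation}\label{Sk}
S_k=\frac1{\Theta_k}\sum_{n=k}^{n_k}\tau_nJ_n.
\end{equation}
This is the convolution with a smooth probability density supported in $B_{r_k}$. Thus $S_k$ is a contraction in $L^p$, and $S_ku\to u$ in $L^p$ for $1\le p<\infty$. The operators $S_k$ depend on $\omega$ and $\rho$, but not on the coefficients.

\begin{theorem}\label{commutator}
Assume (O) and (H$_q$), and let $1<p<\infty$ and $\frac1s=\frac1p+\frac1q<1$. Then for every $u\in L^p(\R^d)$
$$\|\D S_ku-S_k\D u\|_s\le C\|g\|_q\|u\|_p\quad\text{and}\quad\lim_{k\to\infty}\|\D S_ku-S_k\D u\|_s=0.$$
If $a=0$, then the commutators tend to zero in the operator norm:
$$\|\D S_ku-S_k\D u\|_s\le Ck^{-1}\|g\|_q\|u\|_p.$$
\end{theorem}
\begin{proof}
By \eqref{identity} and \eqref{Sk},
$$\D S_ku-S_k\D u=\frac1{\Theta_k}\sum_{n=k}^{n_k}T_nu+\frac1{\Theta_k}\sum_{n=k}^{n_k}\tau_n(I-J_n)(aJ_nu).$$
By Lemma~\ref{uniform} the first term is bounded in $L^s$ by $Ck^{-1}\|g\|_q\|u\|_p$. The second term is absent if $a=0$. In general it is a convex combination of the functions
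$$(I-J_n)(aJ_nu)=(I-J_n)(au)+(I-J_n)\big(a(J_nu-u)\big),\qquad n\ge k.$$
Their norms in $L^s$ are at most $2\|g\|_q\|u\|_p$. They tend to zero as $n\to\infty$, because $au\in L^s$ and $J_nu\to u$ in $L^p$.
\end{proof}

\begin{corollary}\label{local}
Assume (O), (A1) and (A2). Let $u\in L^p$, $1<p<\infty$, have compact support in $\Omega$. Then $LS_ku-S_kLu\to0$ in $L^p$.
\end{corollary}
Here $Lu$ is only required to be a distribution.
\begin{proof}
Take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $\supp u$. Since $|x-y|\le\omega(|x-y|)$ for $|x-y|\le1$, the matrices $\zeta A_j$ satisfy (H$_\infty$). Let $\widetilde\D$ be the corresponding operator, and let $\widetilde B=\zeta(B-a)$. On $u$, and on $S_ku$ for large $k$, the operator $L$ agrees with $\widetilde\D+\widetilde B$. Theorem~\ref{commutator} applies to $\widetilde\D$. Both $\widetilde BS_ku$ and $S_k(\widetilde Bu)$ converge to $\widetilde Bu$ in $L^p$.
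\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}
\noindent{\bf Part (i).}
Suppose first that $u\in W^p_L(\Omega)$ has compact support. Then $S_ku\in C_c^\infty(\Omega)$ for large $k$, and $S_ku\to u$, $S_kLu\to Lu$ in $L^p$. By Corollary~\ref{local}, $S_ku\to u$ in $W^p_L(\Omega)$.

For general $u$ we use the partition argument of \cite{MS}. Let $\{\Omega_i\}_{i\ge1}$ be a locally finite cover of $\Omega$ by open sets $\Omega_i\Subset\Omega$, and let $\psi_i\in C_c^\infty(\Omega_i)$ form a partition of unity. By \eqref{leibniz}, $\psi_iu\in W^p_L(\Omega)$. Given $\varepsilon>0$, choose $w_i\in C_c^\infty(\Omega_i)$ within distance $2^{-i}\varepsilon$ of $\psi_iu$. The function $w=\sum_iw_i$ is smooth, and $w-u=\sum_i(w_i-\psi_iu)$ has norm at most $\varepsilon$ in $W^p_L(\Omega)$.

\medskip
\noindent{\bf Part (ii).}
We construct solutions of $Lu=0$ and $L^tv=0$ whose joint flux into the origin does not vanish. Let first $d=2$, with polar coordinates $(r,\theta)$. Put
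$$h(r)=\int_0^r\omega(s)\,ds,\qquad\text{so that}\qquad\tfrac12r\omega(r)\le h(r)\le r\omega(r).$$
Let $(k_1,k_2)=(1,2)$ and $(l_1,l_2)=(1,0)$. For $\mu,\nu\in\{1,2\}$ set $c_{\mu\nu}=k_\mu/p+l_\nu/p'>0$ and
$$Q_{\mu\nu}(\theta)=\frac{e^{i(k_\mu-l_\nu)\theta}}{c_{\mu\nu}},\qquad U_\nu(\theta)=(-1)^\nu e^{il_\nu\theta},\qquad V_\mu(\theta)=(-1)^\mu e^{-ik_\mu\theta}.$$
Since $l_\nu+(k_\mu-l_\nu)/p=c_{\mu\nu}=k_\mu-(k_\mu-l_\nu)/p'$, we have
\begin{equation}\label{ode}
QU'+\tfrac1pQ'U=0,\qquad Q^TV'+\tfrac1{p'}(Q')^TV=0,
\end{equation}
where a prime on $Q$, $U$ or $V$ is the derivative in $\theta$. Furthermore,
\begin{equation}\label{flux}
V\cdot Q'U=i\sum_{\mu,\nu}(-1)^{\mu+\nu}\frac{k_\mu-l_\nu}{c_{\mu\nu}}=i\Big(0-p-\frac p{p+1}+p\Big)=-\frac{ip}{p+1}.
\end{equation}

Take $\zeta\in C_c^\infty(\R^2)$ equal to $1$ on $B_1$ and define
$$\Psi=\zeta\,h(r)Q(\theta),\qquad A_1=-\pa_2\Psi,\qquad A_2=\pa_1\Psi,\qquad B=0.$$
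Then $\Psi\in C^1_c$ and $a=0$. We check the modulus of continuity. The entries of $\nabla(hQ)$ are sums of terms $\gamma(r)e(\theta)$, where $e$ is smooth and periodic, and $\gamma(r)$ is either $\omega(r)$ or $h(r)/r=\int_0^1\omega(sr)\,ds$. In both cases $0\le\gamma\le\omega$ and $|\gamma(r)-\gamma(\tilde r)|\le\omega(|r-\tilde r|)$. For $0<|x|\le|y|$ the increment of such a term between $x$ and $y$ is therefore at most
$$C\omega(|x-y|)+C\omega(|x|)\min\Big\{1,\frac{|x-y|}{|x|}\Big\}\le C\omega(|x-y|),$$
by \eqref{concave}. The factor $\zeta$ does not affect this conclusion.

In $B_1\setminus\{0\}$ we have
$$Lw=\frac1r\big(h'Q\,\pa_\theta w-hQ'\,\pa_rw\big),$$
and $-L^t$ is given by the same formula with $Q^T$ in place of $Q$. By \eqref{ode} the functions
$$u=h(r)^{-1/p}U(\theta),\qquad v=h(r)^{-1/p'}V(\theta)$$
satisfy $Lu=0$ and $L^tv=0$ there. Since (O) fails,
$$\int_{B_1}\big(|u|^p+|v|^{p'}\big)\,dx\le C\int_0^1\frac{r\,dr}{h(r)}\le C\int_0^1\frac{dr}{\omega(r)}<\infty.$$
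Both equations hold in the sense of distributions in the whole disc. Indeed, $|A_j|\le C\omega(r)$, so integration by parts against a test function outside $B_\varepsilon$ produces boundary terms of order $h(\varepsilon)^{1/p'}$ and $h(\varepsilon)^{1/p}$, which tend to zero.

Now let $\Omega$ contain the origin. Choose $\psi\in C_c^\infty(\Omega\cap B_1)$ equal to $1$ on a disc $B_\delta$, and a radial $\chi\in C_c^\infty(B_\delta)$ equal to $1$ near the origin. By \eqref{leibniz}, $\psi u\in W^p_L(\Omega)$. The function $L^t(\chi v)=r^{-1}\chi'(r)h(r)(Q')^Tv$ is bounded and has compact support. Therefore the functional
$$\Lambda(w)=\int_\Omega\big(w\cdot L^t(\chi v)-Lw\cdot\chi v\big)\,dx$$
is continuous on $W^p_L(\Omega)$. It vanishes on smooth functions, by the definition of the distribution $L^t(\chi v)$, and hence on $H^p_L(\Omega)$. On the other hand, by \eqref{flux},
$$\Lambda(\psi u)=\int_0^\delta\chi'(r)\,dr\int_0^{2\pi}V\cdot Q'U\,d\theta=\frac{2\pi ip}{p+1}\ne0.$$
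Thus $\psi u\notin H^p_L(\Omega)$.

If $d>2$, we regard $A_1,A_2,u,v$ as independent of $x''=(x_3,\dots,x_d)$ and put $A_j=0$ for $j\ge3$. The same proof applies with $\chi(r)\eta(x'')$ in place of $\chi$, where $\eta$ is smooth, has small support and satisfies $\int\eta=1$. \qed

\section{Proofs of Theorems \ref{fields} and \ref{hyp}}\label{proof2}
When the fields are real it is enough to consider real functions. We say that $u$ satisfies the chain rule if
\begin{equation}\label{chain}
X\beta(u)=\beta'(u)Xu\quad\text{for all }\beta\in C^1(\R)\text{ with bounded derivative}.
\end{equation}
Smooth functions have this property. It is preserved when $u_k\to u$ and $Xu_k\to Xu$ in $L^1_{\rm loc}$, as one sees by passing to a subsequence converging a.e. In particular, every element of $H^p_X$ satisfies the chain rule.

\medskip
\noindent{\bf Proof of Theorem \ref{fields}(i).}
By Theorem~\ref{main} only $p=1$ remains. By the partition argument of Section~\ref{proof1} it suffices to approximate a compactly supported $u\in W^1_X(\Omega)$ by smooth functions supported near $\supp u$. After multiplying the fields by a cut-off function we can apply Lemma~\ref{L1chain} from the appendix to each of them. So $u$ satisfies \eqref{chain}. Consequently the bounded functions $l\tanh(u/l)$ converge to $u$ in $W^1_X(\Omega)$ as $l\to\infty$, and we may assume that $u$ is bounded.

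Then $u\in L^2$, and Corollary~\ref{local} shows that $XS_ku-S_kXu\to0$ in $L^2$. The supports stay in a fixed compact set, so the convergence holds also in $L^1$. Since $S_ku\to u$ and $S_kXu\to Xu$ in $L^1$, the proof is finished. \qed

\medskip
The counterexample follows the scheme of Aizenman \cite{Ai} and Depauw \cite{De}, in which a function is mixed completely in finite time. For time dependent divergence free fields with an arbitrary non-Osgood modulus in space, nonuniqueness for the continuity equation was shown by Colombo and Kumar \cite{CK}. We need the modulus in all variables. For this we use the smooth mixing flows of Alberti, Crippa and Mazzucato \cite{ACM}, in the form recorded by Bru\`e and De Lellis \cite[Theorem 4.1]{BDL}.

\begin{proposition}\label{mixer}
There are smooth divergence free fields $v_n$ and smooth real functions $\vartheta_n$ on $[0,1]\times\T^2$, $n\ge1$, such that
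$$\pa_t\vartheta_n+v_n\cdot\nabla\vartheta_n=0,\qquad\vartheta_n(1,\cdot)=\vartheta_{n+1}(0,\cdot).$$
Moreover, $\vartheta_n(t,\cdot)$ has mean zero and, with $C$ independent of $n$ and $t$,
\begin{gather*}
|v_n|+|\pa_tv_n|\le C5^{-n},\qquad|\nabla v_n|\le C,\\
|\vartheta_n|\le C,\qquad\|\vartheta_n(t)\|_{L^2(\T^2)}=1,\qquad\|\vartheta_n(t)\|_{\dot H^{-1}(\T^2)}\le C5^{-n}.
\end{gather*}
\end{proposition}

\noindent{\bf Proof of Theorem \ref{fields}(ii).}
We may take $d=3$, with variables $z=(t,y)\in\R\times\R^2$, since further variables enter only as parameters. Let $\sigma_n=5^{-n}/\omega(5^{-n})$. Then
$$\sum_n\sigma_n\le\frac54\sum_n\int_{5^{-n-1}}^{5^{-n}}\frac{ds}{\omega(s)}<\infty,$$
and the times $t_n=-\sum_{m\ge n}\sigma_m$ increase to $0$. Let $\eta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. For $t=t_n+\sigma_ns$, $0\le s\le1$, define
$$v(t,y)=\sigma_n^{-1}\eta'(s)\,v_n(\eta(s),y),\qquad u(t,y)=\vartheta_n(\eta(s),y).$$
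Put $v=0$, $u=\vartheta_1(0,\cdot)$ for $t<t_1$, and $v=0$, $u=0$ for $t\ge0$.

The $n$-th piece of $v$, extended by zero, is smooth and bounded by $C\omega(5^{-n})$. Its derivatives in $y$ are bounded by $C/\sigma_n$, and its derivative in $t$ by $C\omega(5^{-n})/\sigma_n\le C/\sigma_n$. By \eqref{concave} its increment between $z$ and $z'$ is at most
$$C\omega(5^{-n})\min\{1,5^n|z-z'|\}\le C\omega(|z-z'|).$$
The pieces have disjoint supports. Hence $X=\pa_t+v\cdot\nabla_y$ is a bounded divergence free field with the required modulus.

The function $u$ is bounded, $Xu=0$ for $t\ne0$, and $u(t)\rightharpoonup0$ in $L^2(\T^2)$ as $t\uparrow0$. Therefore $Xu=0$ in the sense of distributions in $\R^3$, and $\psi u\in W^p_X(\R^3)$ for every $\psi\in C_c^\infty(\R^3)$. Suppose that all these functions belonged to $H^p_X(\R^3)$. Applying \eqref{chain}, with $\beta(s)=s^2$ on the range of $u$, on open sets where $\psi=1$, we would get $X(u^2)=0$ in $\R^3$. By periodicity $\int_{\T^2}u^2(t,y)\,dy$ would then be constant. But it equals $1$ for $t<0$ and $0$ for $t>0$. \qed

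\medskip
\noindent{\bf Proof of Theorem \ref{hyp}(i).}
Since the $A_j$ are Hermitian, for a.e.~$t$ we have
\begin{equation}\label{skew}
2\Re(Lw,w)=2\Re(Bw,w)-(aw,w)\quad\text{for all }w\in H^1(\R^d).
\end{equation}
For $w\in C_c^\infty$ this follows from the definition of $a$, and the general case follows by density.

To prove existence, observe that $J_n^*LJ_n$ is a bounded operator in $L^2$ whose norm is integrable in $t$. So the equation $\pa_tu^n+J_n^*LJ_nu^n=f$, $u^n(0)=u_0$, has a solution in $W^{1,1}(0,T;L^2)$. By \eqref{skew} with $w=J_nu^n$ and Gronwall's lemma, the sequence $u^n$ is bounded in $L^\infty(0,T;L^2)$. For every test function $\varphi$ we have $J_n^*L^tJ_n\varphi\to L^t\varphi$ in $L^1(0,T;L^2)$. Hence any weak-star limit of a subsequence is a weak solution.

Now let $u$ be an arbitrary weak solution and put $w^k=S_ku$. Then $w^k\in L^\infty(0,T;H^1)\cap W^{1,1}(0,T;L^2)$, $w^k(0)=S_ku_0$ and
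$$\pa_tw^k+Lw^k=f^k:=S_kf+(LS_ku-S_kLu).$$
We apply Theorem~\ref{commutator} for a.e.~$t$, with $q=\infty$ and $g=\lambda(t)$. The term in parentheses tends to zero in $L^2$, and its norm is at most $C\lambda(t)\|u(t)\|_2$. By dominated convergence $f^k\to f$ in $L^1(0,T;L^2)$.

By \eqref{skew}, the functions $w^k$ and their differences satisfy \eqref{energy} with the corresponding data. Gronwall's lemma gives
$$\sup_{t}\|w^k(t)-w^l(t)\|_2\le C\big(\|S_ku_0-S_lu_0\|_2+\|f^k-f^l\|_{L^1(0,T;L^2)}\big).$$
Thus $w^k\to u$ in $C([0,T];L^2)$, and \eqref{energy} follows in the limit. Uniqueness follows from \eqref{energy} for the difference of two solutions and Gronwall's lemma. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{hyp}(ii).}
Let $L$ be the system from Theorem~\ref{main}(ii) for $p=2$. Let $L_1$ be its closure on $C_c^\infty(\R^d)$ and $L_2$ its weak extension. These are two different closed, densely defined operators in $L^2$. Hence
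$$\mathcal G_i=\begin{pmatrix}0&-L_i^*\\L_i&0\end{pmatrix},\qquad i=1,2,$$
are two different skew-adjoint operators. Since $a=0$, both of them agree on $C_c^\infty$ with
$$\sum_j\begin{pmatrix}0&A_j^*\\A_j&0\end{pmatrix}\pa_j,$$
and this system satisfies (A3). For every $u_0\in L^2$ the functions $e^{-t\mathcal G_1}u_0$ and $e^{-t\mathcal G_2}u_0$ are therefore continuous, norm preserving weak solutions of the same Cauchy problem. The generators differ, so for some $u_0$ these solutions differ on $[0,T]$. \qed

\section{Examples}\label{examples}
Condition (O) is satisfied by moduli which behave near zero like $s\ln\frac1s$ or $s\ln\frac1s\ln\ln\frac1s$. It fails for $s(\ln\frac1s)^{1+\varepsilon}$, $\varepsilon>0$, and for $s^\alpha$, $0<\alpha<1$. An Osgood modulus need not be bounded by any power of $s$. To see this, put $y_0=1$, $c_j=e^{-1/y_j}$ and $y_{j+1}=y_je^{-1/c_j}$. Up to normalization, let $\omega^{-1}$ be the convex function vanishing at zero with slope $c_j$ on $(y_{j+1},y_j)$ and slope $c_0$ on $(1,\infty)$. Each interval $(y_{j+1},y_j)$ contributes $c_j\ln(y_j/y_{j+1})=1$ to the integral in (O). On the other hand $\omega^{-1}(y_j)\le c_j$, that is, $\omega(c_j)\ge1/\ln(1/c_j)$.

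Let $L$ satisfy (A1), (A2) and (O) on $\R^d$, with $|A_j(x)|\le C(1+|x|)$. By \eqref{leibniz} the usual cut-offs $\psi(x/R)u$ converge to $u$ in $W^p_L(\R^d)$. Thus $C_c^\infty(\R^d)$ is dense in $W^p_L(\R^d)$ for $1<p<\infty$. In particular, if the $A_j$ and $V\in L^\infty_{\rm loc}$ are Hermitian, the Dirac type operator
$$-i\Big(\sum_jA_j\pa_j+\frac a2\Big)+V$$
is essentially self-adjoint on $C_c^\infty(\R^d)$, because its adjoint is the weak extension. For real vector fields the same density says that the minimal and the maximal closed forms associated with $\sum_i\int|X_iu|^2dx$ coincide.

Finally, the case $q<\infty$ of Theorem~\ref{commutator} applies to the transport equation. Assume (O), and let $b(t,x)$ be a bounded real field satisfying (H$_q$) for a.e.~$t$, with $g\in L^1(0,T;L^q)$. Let a real function $u\in L^\infty(0,T;L^p(\R^d))$, where $p<\infty$ and $\frac1s=\frac1p+\frac1q<1$, solve $\pa_tu+b\cdot\nabla u=0$. Then
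$$(\pa_t+b\cdot\nabla)S_ku=(\D S_ku-S_k\D u)-\big(aS_ku-S_k(au)\big)\to0\quad\text{in }L^1(0,T;L^s).$$
Multiplying by $\beta'(S_ku)$ and passing to the limit, we find that $\beta(u)$ is a solution for every $\beta$ as in \eqref{chain}. This is a version on $\R^d$ of the renormalization theorem of \cite{DF}. It allows for unbounded solutions, nonzero divergence and every Osgood modulus.

\appendix
\renewcommand{\thetheorem}{\Alph{section}.\arabic{theorem}}
\section{The chain rule in $L^1$}
We use the following case of the theorem of Ambrosio and Bernard \cite{AB}. Let $b:\R^d\to\R^d$ be bounded, with $|b(x)-b(y)|\le C\omega(|x-y|)$ and $\omega$ satisfying (O), and let $\Phi_t$ be its flow. If $(\mu_t)_{t\in[0,1]}$ is a weakly continuous family of signed measures with bounded total variations which solves $\pa_t\mu+\div(b\mu)=0$, then $\mu_t=(\Phi_t)_\#\mu_0$.

\begin{lemma}\label{L1chain}
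Let $b$ be as above, with $\div b\in L^\infty(\R^d)$, and let $X=b\cdot\nabla$. Then every real $u\in W^1_X(\R^d)$ satisfies the chain rule \eqref{chain}.
\end{lemma}
\begin{proof}
Put $\alpha=1+\|\div b\|_\infty$ and consider the equation
\begin{equation}\label{resolvent}
\alpha w+\div(bw)=F.
\end{equation}
It has at most one solution in $L^1$. Indeed, if $F=0$, then $\mu_t=e^{\alpha t}w\,dx$ solves the continuity equation. Hence $e^\alpha\|w\|_1\le\|w\|_1$, and $w=0$.

Let $F\in C_c^\infty$, and let $\Phi^n_t$ be the flow of the smooth field $J_nb$. The function
$$w_n=\int_0^\infty e^{-\alpha t}(\Phi^n_t)_\#F\,dt$$
solves \eqref{resolvent} with $J_nb$ in place of $b$, and $\|w_n\|_1\le\|F\|_1$, $\|w_n\|_\infty\le\|F\|_\infty$. Since $J_nb\to b$ uniformly, a weak-star limit of $w_n$ in $L^\infty$ solves \eqref{resolvent} and obeys the same two bounds. By uniqueness this solution depends linearly on $F$.

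Given $u\in W^1_X(\R^d)$, put $F=\alpha u+\div(bu)\in L^1$. Choose $F_k\in C_c^\infty$ converging to $F$ in $L^1$, and let $u_k\in L^1\cap L^\infty$ be the corresponding solutions. They form a Cauchy sequence in $L^1$, whose limit is $u$ by uniqueness. Also
$$Xu_k=F_k-(\alpha+\div b)u_k\to Xu\quad\text{in }L^1.$$
Each $u_k$ belongs to $W^2_X(\R^d)$, which equals $H^2_X(\R^d)$ by Theorem~\ref{main}. So $u_k$ satisfies the chain rule, and therefore so does $u$.
\end{proof}

\section{Lipschitz boundary}
Since the kernel $\rho$ is arbitrary, it can be placed inside a cone. This gives approximation up to the boundary.

\begin{proposition}
Let $\Omega$ be a bounded domain which is locally the epigraph of a Lipschitz function, and let $1<p<\infty$. Assume (O), and let (A1)--(A2) hold in an open set $\Omega'\supset\overline\Omega$. Then
\begin{enumerate}
\item[(i)] $C^\infty(\overline\Omega)$ is dense in $W^p_L(\Omega)$,
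\item[(ii)] $u\in W^p_L(\Omega)$ belongs to the closure of $C_c^\infty(\Omega)$ if and only if its extension by zero $\tilde u$ belongs to $W^p_L(\Omega')$.
\end{enumerate}
\end{proposition}
\begin{proof}
Functions with compact support in $\Omega$ were treated in Section~\ref{proof1}. By a finite partition of unity and \eqref{leibniz} we may thus assume that $\tilde u$ is supported in a small closed ball $K\subset\Omega'$ centred on $\pa\Omega$. There are an open cone $\Sigma$ and $\delta>0$ such that, for all $z\in\Sigma\cap B_\delta$,
$$x+z\in\Omega\ \text{ if }x\in K\cap\overline\Omega,\qquad x-z\notin\overline\Omega\ \text{ if }x\in K\cap\pa\Omega.$$

For (i) choose $\rho$ supported in $-\Sigma$. Let $f$ be the extension of $Lu$ by zero. The distribution $L\tilde u-f$ is supported in $K\cap\pa\Omega$, so $S_kL\tilde u=S_kf$ in $\Omega$ for large $k$. Corollary~\ref{local}, applied in $\Omega'$, gives $LS_k\tilde u\to Lu$ in $L^p(\Omega)$.

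For (ii) suppose that $\tilde u\in W^p_L(\Omega')$ and choose $\rho$ supported in $\Sigma$. Then $S_k\tilde u\in C_c^\infty(\Omega)$ for large $k$, and $S_k\tilde u\to\tilde u$ in $W^p_L(\Omega')$ by Corollary~\ref{local}. The converse holds because extension by zero preserves the graph norm on $C_c^\infty(\Omega)$.
\end{proof}

\end{document}
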